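\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Nilpotency degree in the cohomology of finite $p$-groups}
\author{Claude}
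\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every prime $p$, the nilpotency degrees of classes in the mod $p$ cohomology of finite $p$-groups are unbounded, already for metabelian groups of exponent $p^2$. The same construction gives nilpotent torsion classes of arbitrarily large order and nilpotency degree in complex cobordism, and in Morava $E$-theory of any fixed height $n\geq2$. We also show that the mod $p$ cohomology algebra of every finite connected complex embeds in that of a finite $p$-group.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $G$ be a finite group, and let $H^*(G)$ denote the cohomology ring of $G$ with coefficients in $\F_p$. By a theorem of Quillen \cite{Quillen}, a class in $H^*(G)$ that restricts to zero on every elementary abelian $p$-subgroup is nilpotent. This article is about the \emph{nilpotency degree} of a nilpotent class $\xi$, namely the integer
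\[
\min\{m\geq1 \ : \ \xi^m=0\}.
\]
For $\xi$ of even degree, it determines how many times the Frobenius map $\xi\mapsto\xi^p$ has to be applied before the class vanishes.

Upper bounds that depend on the group have been studied extensively; see for instance \cite{PY}, \cite{Kuhn}, \cite{Totaro}. Whether there is a bound that depends only on $p$ is a different problem. For $p=2$, Avrunin and Carlson \cite{AC} showed in 1993 that there is none (see also \cite{IK}). For odd $p$, it was for some time unknown whether a nilpotent class can even satisfy $\xi^p\neq0$. Minh found such classes, first for $p=3$ \cite{Minh3} and then for every odd prime \cite{Minhp}. To our knowledge, these are the best examples available, and the existence of a uniform bound has remained open for every odd $p$. Our first result settles the problem.

\begin{theoremx}[see Theorem \ref{thm-ordinary} and Corollary \ref{cor-every}]\label{theoremA}
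Let $p$ be a prime, let $r\geq1$, and let $V=(\Z/p)^r$. There is a surjection of finite $p$-groups $\pi\colon G\to V$, with elementary abelian kernel, such that:
\begin{enumerate}
\item The inflation $\pi^*\colon H^i(V)\to H^i(G)$ is injective for all $i\leq p^{r-1}$.
\item Every class of positive degree in the image of $\pi^*$ is nilpotent.
\end{enumerate}
In particular, every integer $m\geq2$ is the nilpotency degree of a class in the mod $p$ cohomology of a finite metabelian group of exponent $p^2$.
\end{theoremx}

The same problem can be posed for other complex oriented cohomology theories $R$. Here the abelian subgroups take the place of the elementary abelian ones. A class in $R^*(BG)$ that vanishes on all of them is nilpotent, and it is torsion by the work of Hopkins, Kuhn, and Ravenel \cite{HKR}. These are the classes that generalized character theory cannot see. In complex $K$-theory there are none \cite{Atiyah}. For Morava $E$-theory of height $n\geq2$, the examples of Kriz \cite{Kriz} and of Kriz and Lee \cite{KL} show that $E^*(BG)$ need not be free and concentrated in even degrees when $p$ is odd. They do not say how large the torsion and the nilpotence can be. Our second result is that neither is bounded in terms of $p$ and $n$.

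\begin{theoremx}[see Theorem \ref{thm-Morava}]\label{theoremB}
Let $p$ be a prime, let $E$ be Morava $E$-theory of height $n\geq2$ at $p$, and let $b\geq1$. There are a finite metabelian $p$-group $G$ and a sum of $p+1$ one-dimensional representations of $G$ whose Euler class $x$ has the following properties, both in $MU^*(BG)$ and in $E^*(BG)$:
\begin{enumerate}
\item It restricts to zero on every abelian subgroup, it is nilpotent, and it is killed by a power of $p$.
\item It satisfies $p^bx^b\neq0$.
\end{enumerate}
\end{theoremx}

Both theorems come from one construction. Given a finite $p$-group $W$, we form an extension $G\to W$ in which no element of order $p$, and if we wish no non-cyclic abelian subgroup, can be lifted. The difficulty is to show that such an extension does not destroy the cohomology of $W$. For this we arrange that $W$ has an abelian direct factor of large rank. In low degrees, the classes that could die in $G$ then come from subgroups of small rank, so they are killed by a power of a certain Euler class, and this Euler class is a non-zero-divisor.

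The ingredients are classical. The spaces we use are obtained by Serre's coinduction construction \cite{Serre}. For Theorem \ref{theoremA} they are tori, and they give torsion-free space groups with permutation lattice, of the kind studied by Cliff and Weiss \cite{CW}. The use of Euler classes is modeled on the localization theorem for transformation groups \cite{Quillen}, \cite{tomDieck}.

If one gives up all control on the group, much more than a truncated polynomial ring can be found inside $H^*(G)$. The next statement is independent of the construction above. We deduce it from deep results of Charney and Davis \cite{CD}, Lafont and Ruffoni \cite{LR}, and Minasyan and Zalesskii \cite{MZ}. It can be viewed as a weak analogue, for finite groups, of the theorem of Kan and Thurston \cite{KT}.

\begin{theoremx}[see Theorem \ref{thm-universal}]\label{theoremC}
For every prime $p$ and every finite connected CW complex $X$, there are a finite $p$-group $G$ and an injective homomorphism of graded rings $H^*(X;\F_p)\to H^*(G)$ that commutes with the Steenrod operations.
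\end{theoremx}

In Section \ref{sec-background} we state the detection theorems that we need, and we establish the injectivity of multiplication by the Euler class. In Section \ref{sec-extensions} we construct the extensions and show that they preserve cohomology in a range of degrees. The three theorems above are proved in Section \ref{sec-classes}, and Section \ref{sec-examples} contains examples.

\section{Background}\label{sec-background}

Throughout, $p$ is a fixed prime, and ordinary cohomology has coefficients in $\F_p$ unless others are displayed. If a finite group $W$ acts on a space $Y$, we write $Y_{hW}=EW\times_WY$.

A \emph{character} of $W$ is a homomorphism $\chi\colon W\to U(1)$. If $R$ is a complex oriented ring spectrum, we denote by $c(\chi)\in R^2(BW)$ its first Chern class. It vanishes when $\chi$ is trivial, and products of characters correspond to sums in the formal group law of $R$.

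\subsection{Detection on abelian subgroups}

\begin{Theorem}[Quillen \cite{Quillen}]\label{thm-Quillen}
Let $G$ be a finite group. A class in $H^*(G)$ that restricts to zero on every elementary abelian $p$-subgroup is nilpotent.
\end{Theorem}

\begin{Theorem}[Hopkins--Kuhn--Ravenel]\label{thm-HKR}
Let $R$ be a complex oriented ring spectrum, and let $G$ be a finite $p$-group. A class $x\in R^*(BG)$ that restricts to zero on every abelian subgroup is killed by a power of $p$, and is nilpotent.
\end{Theorem}

\begin{proof}
By \cite[Theorem A]{HKR}, restriction to the abelian subgroups becomes injective after inverting $|G|$. This gives the first claim.

For the second, let $F$ be the manifold of complete flags in a faithful unitary representation of $G$. It is a finite $G$-CW complex with abelian stabilizers, and $R^*(BG)\to R^*(F_{hG})$ is injective by the projective bundle theorem. The relative Borel cohomology of two consecutive skeleta of $F$ is a sum of shifts of modules $R^*(BA)$ with $A$ abelian, and $x$ kills each of these. Hence $x^{\dim F+1}$ kills $R^*(F_{hG})$, and so it is zero.
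\end{proof}

\subsection{Cohomology theories of finite length}

In this subsection and in Section \ref{sec-extensions}, $R$ is a connective $E_\infty$-ring spectrum with a complex orientation, and $\m\subseteq\pi_0R$ is a maximal ideal whose residue field $\kappa$ has characteristic $p$. We let $I\subseteq R^*$ be the ideal $\m\oplus\pi_{>0}R$.

\begin{Definition}
An $R$-module spectrum $h$ has \emph{length at most $a$} if the $\pi_0R$-module $\bigoplus_m\pi_mh$ has a composition series with at most $a$ factors, all isomorphic to $\kappa$.
\end{Definition}

For Theorem \ref{theoremA} only the case $R=h=H\F_p$ and $a=1$ is needed. In general, refining the Postnikov tower shows that $h$ is built by cofiber sequences of $R$-modules from at most $a$ shifts of $H\kappa$. Therefore
\begin{equation}\label{eq-killed}
I^a\cdot h^*(Z)=0\quad\text{for every CW complex } Z.
\end{equation}

\begin{Notation}\label{not-Euler}
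Let $a,r\geq1$, and let $V=(\Z/p^a)^r$. A character of $V$ is \emph{primitive} if it has order $p^a$. We set
\[
e=\prod_{\chi\text{ primitive}}c(\chi)\in R^*(BV),
\]
and we write $e_{\Z}\in H^*(V;\Z)$ for the corresponding product of integral Chern classes. The same symbols denote the pullbacks of these classes.
\end{Notation}

\begin{Lemma}\label{lem-regular}
If $h$ has length at most $a$, then multiplication by $e$ is injective on $h^*(Z\times BV)$ for every CW complex $Z$.
\end{Lemma}

\begin{proof}
Embed $V$ in the torus $U(1)^r$. Each primitive character is the restriction of a character $(z_1,\dots,z_r)\mapsto\prod z_i^{n_i}$ in which some $n_i$ is prime to $p$. Thus $e$ is the restriction of a class $\tilde e\in R^*[[t_1,\dots,t_r]]$ whose reduction modulo $I$ is a product of nonzero linear forms in $\kappa[t_1,\dots,t_r]$. For $0\leq i\leq r$, set
\[
Z_i=Z\times(B\Z/p^a)^i\times(\CP^\infty)^{r-i}.
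\]
We show by induction on $i$ that $\tilde e$ acts injectively on $h^*(Z_i)$.

For $i=0$ we have $h^*(Z_0)=h^*(Z)[[t_1,\dots,t_r]]$. By \eqref{eq-killed}, the submodules $(I^jh^*(Z))[[t_1,\dots,t_r]]$ form a finite filtration. Each quotient is a module of power series with coefficients in a $\kappa$-vector space. On it, $\tilde e$ acts as a nonzero homogeneous polynomial over $\kappa$, hence injectively.

For $i\geq1$, the space $Z_i$ is a circle bundle over $Z_{i-1}$ with Euler class $[p^a](t_i)$. The $p$-series has the form $[p](t)=t\,u(t)$, where all coefficients of $u$ lie in $I$. By iteration, all coefficients of $[p^a](t)$ lie in $I^a$. Since $Z_{i-1}$ is the product of a space $Z'$ with the $i$-th copy of $\CP^\infty$, we have $h^*(Z_{i-1})=h^*(Z')[[t_i]]$, and $[p^a](t_i)$ acts as zero on this module by \eqref{eq-killed}. The Gysin sequence is then a short exact sequence of $R^*[[t_1,\dots,t_r]]$-modules
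\[
0\to h^*(Z_{i-1})\to h^*(Z_i)\to h^{*-1}(Z_{i-1})\to0,
\]
which completes the induction.
\end{proof}

\section{Extensions that preserve cohomology in low degrees}\label{sec-extensions}

Let $W$ be a finite $p$-group, let $k\geq1$, and let $\A_k$ be the set of subgroups of $W$ that can be generated by at most $k$ elements. For $A\in\A_k$, choose a minimal generating set, and let $Y_A$ be the corresponding Cayley graph. It has one oriented edge from $g$ to $gs$ for each $g\in A$ and each generator $s$. Thus $Y_A$ is a finite connected graph on which $A$ acts freely. Consider the space
\[
Y=\prod_{A\in\A_k}\Map_A(W,Y_A),
\]
where $\Map_A(W,Y_A)$ consists of the maps $\varphi\colon W\to Y_A$ with $\varphi(gw)=g\varphi(w)$ for all $g\in A$. An element $v\in W$ acts by $(v\varphi)(w)=\varphi(wv)$.

Let $S=\bigsqcup_{A\in\A_k}A\backslash W$. Restricting maps to cosets gives
\begin{equation}\label{eq-product}
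Y=\prod_{s\in S}Y_s,\qquad\text{where } Y_s=\Map_A(s,Y_A)\cong Y_A\text{ for } s\in A\backslash W.
\end{equation}
An element $v\in W$ permutes the factors, carrying $Y_s$ homeomorphically onto $Y_{sv^{-1}}$. Since $Y$ is connected, we have an exact sequence
\[
1\to\pi_1(Y)\to\pi_1(Y_{hW})\to W\to1.
\]
The kernel $\Phi$ of $\pi_1(Y)\to H_1(Y;\F_p)$ is characteristic in $\pi_1(Y)$, hence normal in $\pi_1(Y_{hW})$.

\begin{Definition}
We set $G(W,k)=\pi_1(Y_{hW})/\Phi$, and we denote by $\pi\colon G(W,k)\to W$ the natural surjection.
\end{Definition}

The kernel of $\pi$ is $H_1(Y;\F_p)$, so $G(W,k)$ is a finite $p$-group. We first describe how its subgroups map to $W$.

\begin{Lemma}\label{lem-subgroups}
Let $G=G(W,k)$.
\begin{enumerate}
\item If $A\in\A_k$, and $\widetilde A\to A$ is a surjection with kernel of order $p$, then $\pi\colon\pi^{-1}(A)\to A$ lifts to a homomorphism $\pi^{-1}(A)\to\widetilde A$.
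\item Every element of order $p$ in $G$ lies in the kernel of $\pi$.
\item If $k\geq2$, then every abelian subgroup of $G$ has cyclic image in $W$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The preimage of $A$ in $\pi_1(Y_{hW})$ is $\pi_1(Y_{hA})$. Projecting to the factor $\Map_A(W,Y_A)$ and evaluating at $1\in W$ gives an $A$-equivariant map $Y\to Y_A$. Hence $\pi_1(Y_{hA})\to A$ factors through $\pi_1((Y_A)_{hA})$. This is the fundamental group of the graph $Y_A/A$, so it is free, and we obtain a lift $\pi_1(Y_{hA})\to\widetilde A$. The lift sends $\pi_1(Y)$ into a group of order $p$. It therefore kills $\Phi$ and descends to $\pi^{-1}(A)$.

(2) Suppose that $g$ has order $p$ and $\pi(g)\neq1$. Apply (1) to $A=\langle\pi(g)\rangle$ and $\widetilde A=\Z/p^2$. The image of $g$ generates $\Z/p^2$, which is impossible.

(3) A non-cyclic abelian $p$-group has a non-cyclic subgroup with two generators. So it suffices to exclude that $g,g'\in G$ commute while $A=\langle\pi(g),\pi(g')\rangle$ is not cyclic. In that case $A/A^p\cong(\Z/p)^2$. Let $P$ be a non-abelian group of order $p^3$, identify $P/Z(P)$ with $A/A^p$, and apply (1) to the pullback of $P$ to $A$. The images of $g$ and $g'$ in $P$ commute, and they generate $P$ together with its center. Then $P$ is abelian, a contradiction.
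\end{proof}

For the rest of the section we assume that
\[
W=Q\times V,\qquad V=(\Z/p^a)^r,\qquad r\geq k,
\]
where $Q$ is any finite $p$-group. The classes $e$ and $e_\Z$ of Notation \ref{not-Euler} are pulled back to $BW$ along the projection onto $V$.

\begin{Lemma}\label{lem-support}
Let $M$ be an abelian group, and let $0<j<p^{r-k}$. Then $e_\Z$ annihilates $H^*(W;H^j(Y;M))$.
\end{Lemma}

\begin{proof}
By \eqref{eq-product} and the K\"unneth formula,
\[
H^j(Y;M)=\bigoplus_{T\subseteq S,\ |T|=j}\Big(\bigotimes_{s\in T}H^1(Y_s;\Z)\Big)\otimes M.
\]
The group $W$ permutes the summands in the same way as it permutes the sets $T$. Hence $H^j(Y;M)$ is a direct sum of modules induced from the setwise stabilizers $W_T$. By Shapiro's lemma, it is enough to prove that $e_\Z$ restricts to zero on each $W_T$.

Choose $s=Aw\in T$. Its stabilizer in $W$ is $w^{-1}Aw$, so the subgroup $W_T\cap w^{-1}Aw$ has index at most $j$ in $W_T$. Let $B_0\subseteq B$ be the projections to $V$ of this subgroup and of $W_T$. The group $B_0$ is contained in the projection of $A$, which is abelian and generated by at most $k$ elements. So $B_0$ is generated by at most $k$ elements as well. Since $[B:B_0]\leq j<p^{r-k}$, the group $B$ is generated by fewer than $r$ elements.

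It follows that the $\Z/p^a$-module $V/B$ has a presentation with $r$ generators and fewer than $r$ relations. By the Smith normal form, it has a direct summand isomorphic to $\Z/p^a$. Thus some primitive character of $V$ is trivial on $B$, and the corresponding factor of $e_\Z$ vanishes on $W_T$.
\end{proof}

We can now prove the main result of the section.

\begin{Theorem}\label{thm-injective}
Let $W=Q\times(\Z/p^a)^r$ with $r\geq k$, and let $G=G(W,k)$. Let $h$ be an $R$-module of length at most $a$, with $\pi_mh=0$ for $m>N$. Then
\[
\pi^*\colon h^i(BW)\to h^i(BG)
\]
is injective for all $i\leq p^{r-k}-N$.
\end{Theorem}

\begin{proof}
Fix such an $i$, and let $x\in h^i(BW)$ satisfy $\pi^*x=0$. The map $Y_{hW}\to BW$ factors through $BG$ up to homotopy, so $x$ vanishes on $Y_{hW}$. Let $CY$ be the cone on $Y$, and set
\[
D^*=h^*\big((CY)_{hW},Y_{hW}\big).
\]
Since $(CY)_{hW}\simeq BW$, the class $x$ is the image of some $d\in D^i$ under an $R^*(BW)$-linear map. By Lemma \ref{lem-regular} with $Z=BQ$, it suffices to show that a power of $e$ kills $d$.

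The skeleta of $BW$ define a decreasing filtration $F^sD^*$, and a spectral sequence
\[
E_2^{s,t}=H^s\big(W;h^t(CY,Y)\big)\Longrightarrow D^{s+t}.
\]
The space $Y$ is a finite product of connected graphs, so its suspension is homotopy equivalent to a wedge of spheres. Hence the Atiyah--Hirzebruch spectral sequence for $h^*(CY,Y)$ collapses. This gives a $W$-invariant filtration of $h^t(CY,Y)$ with at most $a$ nonzero quotients, each of the form
\[
H^{t-1+m}(Y;\pi_mh),\qquad t-1+m>0.
\]

We draw two conclusions. First, only finitely many rows $E_2^{*,t}$ are nonzero, and the filtration of each $D^n$ is finite. Second, if $t\leq i$ and $\pi_mh\neq0$, then
\[
t-1+m\leq i-1+N<p^{r-k}.
\]
By Lemma \ref{lem-support} and the long exact sequences in the cohomology of $W$, the class $e_\Z^a$ annihilates the whole row $E_2^{*,t}$ for every $t\leq i$.

Our spectral sequence is a module over the Atiyah--Hirzebruch spectral sequence for $R^*(BW)$. If $e$ is a product of $q$ first Chern classes, then it has filtration at least $2q$, and it is represented by the image of $e_\Z$ in $H^{2q}(W;\pi_0R)$. Set
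\[
D_t=\bigoplus_nF^{n-t}D^n.
\]
Then $eD_t\subseteq D_t$, and the induced action of $e$ on $D_t/D_{t-1}=E_\infty^{*,t}$ is that of $e_\Z$. It follows that $e^aD_t\subseteq D_{t-1}$ for all $t\leq i$. Finally, $d\in F^0D^i\subseteq D_i$, and $D_t=0$ for $t$ sufficiently negative. Hence a power of $e$ kills $d$.
\end{proof}

\section{Nilpotent classes and torsion classes}\label{sec-classes}

\subsection{Ordinary cohomology}

\begin{Theorem}\label{thm-ordinary}
Let $V=(\Z/p)^r$ with $r\geq1$, and let $G=G(V,1)$. The kernel of $\pi\colon G\to V$ is elementary abelian of rank
\[
p^{r-1}\,\frac{p^r-1}{p-1}.
\]
The inflation $H^i(V)\to H^i(G)$ is injective for $i\leq p^{r-1}$, and every inflated class of positive degree is nilpotent.
\end{Theorem}

\begin{proof}
The graph $Y_A$ is a point if $A$ is trivial. It is a circle for each of the $(p^r-1)/(p-1)$ subgroups $A$ of order $p$, and these have index $p^{r-1}$. So $Y$ is a torus of the stated dimension, and the kernel is $H_1(Y;\F_p)$.

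Injectivity is Theorem \ref{thm-injective} with $R=h=H\F_p$, $a=k=1$, $N=0$, and $Q$ trivial. By Lemma \ref{lem-subgroups}(2), every elementary abelian subgroup of $G$ lies in the kernel of $\pi$. Thus inflated classes of positive degree vanish on all such subgroups, and Theorem \ref{thm-Quillen} applies.
\end{proof}

\begin{Corollary}\label{cor-every}
For every $m\geq2$, there are a finite metabelian group $G$ of exponent $p^2$ and a homogeneous class in $H^*(G)$ of nilpotency degree exactly $m$.
\end{Corollary}

\begin{proof}
Put $n=m-1$, choose $r$ with $2n^2\leq p^{r-1}$, and let $G=G(V,1)$. This group is an extension of two elementary abelian groups, and it has exponent $p^2$ by Lemma \ref{lem-subgroups}(2).

Let $y\in H^2(V)$ be the mod $p$ Chern class of a nontrivial character. All powers of $y$ are nonzero. By Theorem \ref{thm-ordinary}, the class $\xi=\pi^*y$ is nilpotent, and the largest $\ell$ with $\xi^\ell\neq0$ satisfies $\ell\geq n^2$. For $j=\lfloor\ell/n\rfloor$ we have $j\geq n$, and therefore
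\[
jn\leq\ell<jn+n\leq j(n+1).
\]
So $\xi^j$ has nilpotency degree $n+1=m$.
\end{proof}

\begin{Remark}
For these groups, the range in Theorem \ref{thm-ordinary} is optimal up to a factor of $2$. Let $A\subseteq V$ have order $p$, and let $y$ generate $H^2(A)$. Its Evens norm \cite{Evens} lies in $H^{2p^{r-1}}(V)$, and is nonzero because it restricts to $y^{p^{r-1}}$ on $A$. By Lemma \ref{lem-subgroups}(1), the class $y$ inflates to zero on $\pi^{-1}(A)$. Since norms commute with inflation, the norm of $y$ inflates to zero on $G$.
\end{Remark}

\subsection{Morava $E$-theory and complex cobordism}

Let $E$ be the Morava $E$-theory of the Honda formal group of height $n$ over $\F_{p^n}$. It is an even periodic $E_\infty$-ring spectrum \cite{GH}, and $E^0$ is the power series ring in $u_1,\dots,u_{n-1}$ over the Witt vectors of $\F_{p^n}$. We fix a complex orientation $MU\to E$, and we use periodicity to move classes of even degree to degree $0$. Let $\mathbb{G}$ be the formal group of $E$.

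We recall the following from \cite[Section 5]{HKR}. If $Q$ is an elementary abelian $p$-group with character group $Q^*$, then $E^*(BQ)$ is a finitely generated free $E^*$-module concentrated in even degrees. Moreover, $E^0(BQ)$ is the coordinate ring of the finite group scheme $\Hom(Q^*,\mathbb{G}[p])$, and the value of $c(\chi)$ at a point $\lambda$ is the coordinate of $\lambda(\chi)$.

\begin{Theorem}\label{thm-Morava}
Assume that $n\geq2$, and let $b\geq1$. There are a finite metabelian $p$-group $G$ and characters $\chi_0,\dots,\chi_p$ of $G$ such that the following holds for $x=c(\chi_0)\cdots c(\chi_p)$, both in $MU^*(BG)$ and in $E^*(BG)$. The class $x$ restricts to zero on every abelian subgroup, is nilpotent, is killed by a power of $p$, and satisfies $p^bx^b\neq0$.
\end{Theorem}

\begin{proof}
Let $Q=(\Z/p)^2$. Choose characters $\chi_0,\dots,\chi_p$ of $Q$ whose kernels are the $p+1$ subgroups of order $p$, and set $x_Q=c(\chi_0)\cdots c(\chi_p)$. This class restricts to zero on every cyclic subgroup of $Q$.

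We first check that $z=p^bx_Q^b$ is nonzero in $E^0(BQ)$. Let $L$ be an algebraic closure of the fraction field of $E^0$. It has characteristic zero, and $\mathbb{G}[p](L)\cong(\Z/p)^n$. As $n\geq2$, there is an injective homomorphism $\lambda\colon Q^*\to\mathbb{G}[p](L)$. None of the $c(\chi_i)$ vanishes at $\lambda$, so neither does $z$.

Next we detect $z$ in a theory of finite length. By Krull's intersection theorem, there is an integer $\nu$ such that $z\notin J\cdot E^0(BQ)$, where $J=(p^\nu,u_1^\nu,\dots,u_{n-1}^\nu)$. Let $E/J$ be the $E$-module obtained by taking iterated cofibers along this regular sequence. Since $E^*(BQ)$ is free, we have
\[
(E/J)^0(BQ)=E^0(BQ)/J\cdot E^0(BQ).
\]
Let $R=\tau_{\geq0}E$. This is a connective $E_\infty$-ring spectrum with even homotopy groups, so it is complex orientable. For $N\geq0$, the $R$-module
\[
h_N=\tau_{\leq N}\tau_{\geq0}(E/J)
\]
has finite length. On spaces, the spectra $E/J$ and $\tau_{\geq0}(E/J)$ have the same cohomology in degree $0$. So there are natural maps
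\[
E^0(Z)\to(E/J)^0(Z)\to h_N^0(Z).
\]
The groups $h_N^{-1}(BQ)$ are finite, so the Milnor sequence gives $(E/J)^0(BQ)=\varprojlim_Nh_N^0(BQ)$. We can therefore fix $N$ such that $z$ has nonzero image in $h^0(BQ)$, where $h=h_N$.

Now choose $a$ such that $h$ has length at most $a$, and choose $r\geq2$ with $p^{r-2}\geq N$. Let $W=Q\times(\Z/p^a)^r$ and $G=G(W,2)$. Both $W$ and the kernel of $\pi$ are abelian, so $G$ is metabelian. Pull back the characters $\chi_i$ along $G\to W\to Q$.

The map $h^0(BQ)\to h^0(BW)$ is split injective, and $h^0(BW)\to h^0(BG)$ is injective by Theorem \ref{thm-injective}. Thus $p^bx^b\neq0$ in $E^0(BG)$. The same follows in $MU^*(BG)$, because the orientation preserves Chern classes.

Finally, by Lemma \ref{lem-subgroups}(3), every abelian subgroup of $G$ has cyclic image in $Q$. So $x$ restricts to zero on all abelian subgroups, in both theories. The remaining claims follow from Theorem \ref{thm-HKR}.
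\end{proof}

\subsection{Cohomology algebras of finite complexes}

We use the following three published results.
\begin{enumerate}
\item[(a)] For a closed connected oriented PL manifold $M$, strict hyperbolization produces a closed oriented aspherical manifold $M'$ and a map $M'\to M$ of degree one \cite{CD}.
\item[(b)] The fundamental groups obtained in (a) are virtually compact special \cite{LR}.
\item[(c)] Virtually compact special groups are good in the sense of Serre \cite{MZ}. In particular, for such a group $\Gamma$, inflation gives an isomorphism $\varinjlim_UH^*(\Gamma/U)\cong H^*(\Gamma)$, where $U$ runs over the normal subgroups of finite index.
\end{enumerate}

\begin{Theorem}\label{thm-universal}
Let $X$ be a finite connected CW complex. There are a finite $p$-group $G$ and an injective homomorphism of graded rings $H^*(X)\to H^*(G)$ that commutes with the Steenrod operations.
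\end{Theorem}

\begin{proof}
Up to homotopy, $X$ is a finite polyhedron in a Euclidean space. Let $M$ be the double of a regular neighborhood of it. Then $M$ is a closed connected oriented PL manifold that retracts onto $X$, so $H^*(X)$ embeds in $H^*(M)$.

Take $M'\to M$ as in (a). Passing to a component if necessary, we may assume that $M'$ is connected and that the degree is prime to $p$. By Poincar\'e duality, $H^*(M)$ embeds in $H^*(M')=H^*(\Gamma)$, where $\Gamma=\pi_1(M')$. The resulting embedding $\iota\colon H^*(X)\to H^*(\Gamma)$ is induced by a map of spaces, so it respects products and Steenrod operations.

Choose a homogeneous basis of $H^*(X)$ that contains $1$. It is finite. By (b) and (c), the map $\iota$ lifts to a graded linear map $\sigma\colon H^*(X)\to H^*(\Gamma/U)$ with $\sigma(1)=1$, for some $U$. Consider the classes
\[
\sigma(uv)-\sigma(u)\sigma(v)\qquad\text{and}\qquad\sigma(\theta u)-\theta\sigma(u),
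\]
where $u,v$ are basis elements, and $\theta$ is the Bockstein or a reduced power (a Steenrod square if $p=2$). By instability, only finitely many of these classes can be nonzero. All of them vanish in $H^*(\Gamma)$, so by (c) they all vanish once we shrink $U$.

The map $\sigma$ is then a ring homomorphism that commutes with the Steenrod operations, and it is injective because $\iota$ is. To conclude, let $G$ be a Sylow $p$-subgroup of $\Gamma/U$, and compose $\sigma$ with the restriction to $G$, which is injective.
\end{proof}

\section{Examples}\label{sec-examples}

In the first three examples, $V=(\Z/p)^r$, and $\xi\in H^2(G)$ is the inflation of the Chern class of a nontrivial character of $V$.

\begin{Example}[rank one]
For $r=1$, the space $Y$ is a circle on which $V$ acts by rotation. So $\pi_1(Y_{hV})=\Z$ and $G(V,1)=\Z/p^2$. Inflation is injective in degree $1=p^{r-1}$, while $\xi=0$. The range in Theorem \ref{thm-ordinary} is thus exact in this case.
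\end{Example}

\begin{Example}[iterates of Frobenius]
Let $G=G(V,1)$. If $p$ is odd and $r=3$, then $\xi$ is nilpotent and
\[
\xi^{(p^2-1)/2}\neq0,
\]
where the exponent is already larger than $p$. For any $p$ and any $r\geq2$ we have $\xi^{p^{r-2}}\neq0$. Hence no fixed iterate of the Frobenius map kills the classes that vanish on elementary abelian subgroups, even among those of degree $2$.

Since $\log_p|G|\leq3p^{2r-2}$, the nilpotency degree of $\xi$ exceeds $\sqrt{(\log_p|G|)/12}$. We do not know the optimal rate of growth in terms of $|G|$.
\end{Example}

\begin{Example}[subgroups with few generators]
Let $r\geq k\geq2$, and let $G=G(V,k)$. By Lemma \ref{lem-subgroups}(1), the class $\xi$ vanishes on $\pi^{-1}(A)$ for every $A\in\A_k$. It therefore vanishes on every subgroup of $G$ with at most $k$ generators, and by Lemma \ref{lem-subgroups}(3) on every abelian subgroup. Nevertheless, Theorem \ref{thm-injective} gives $\xi^m\neq0$ whenever $2m\leq p^{r-k}$.
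\end{Example}

\begin{Example}[integral cohomology]
Let $W=(\Z/p^a)^r$ and $G=G(W,1)$, and let $\eta\in H^2(G;\Z)$ be the inflation of the Chern class of a primitive character. Apply Theorem \ref{thm-injective} with $R=H\Z$ and $h=H\Z/p^a$. It shows that $\eta^m$ has additive order exactly $p^a$ whenever $0<2m\leq p^{r-1}$.

On the other hand, $\eta$ is nilpotent modulo $p$ by Lemma \ref{lem-subgroups}(2) and Theorem \ref{thm-Quillen}. So a power of $\eta$ is divisible by $p$. Since $|G|$ kills integral cohomology in positive degrees, $\eta$ itself is nilpotent.
\end{Example}

\begin{Example}[truncated polynomial rings]
Applying Theorem \ref{thm-universal} to $X=\CP^{m-1}$ gives a finite $p$-group with a class of degree $2$ whose nilpotency degree is exactly $m$. Unlike Corollary \ref{cor-every}, this argument gives no information on the structure or the order of the group.
\end{Example}

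\end{document}
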